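\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[linktocpage=true,colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corr}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\pt{\partial}
\def\ep{\epsilon}
\def\cA{\mathcal A}
\def\cH{\mathcal H}
\def\cP{\mathcal P}
\def\cR{\mathcal R}
\DeclareMathOperator\GG{G}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\osc{osc}
\DeclareMathOperator\tr{tr}

\begin{document}
\title[Laplacian flow and coassociative fibrations]{Laplacian flow for closed \texorpdfstring{$\GG_2$}{G2} structures: coassociative fibrations and the adiabatic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
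We show that the Laplacian flow on $T^3\times K3$ with small coassociative fibres is governed by a coupled system on $T^3$: a weighted spacelike mean curvature flow together with a diffusion equation for the fibre volume. This justifies Donaldson's adiabatic picture of the flow for these fibrations. We prove that every solution of the limiting system exists for all time and converges. If its periods avoid the walls defined by the roots of the K3 lattice, the Laplacian flow itself exists for all time and converges to a torsion-free $\GG_2$ structure. The initial data need have no symmetry and may have arbitrarily large torsion. For torus fibres the reduction is exact, and every semi-flat closed $\GG_2$ structure on $T^7$ flows to a flat one.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Given a closed $\GG_2$ structure $\varphi_0$ on a compact $7$-manifold $M$, Bryant's Laplacian flow \cite{Bryant} is the initial value problem
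\begin{equation}\label{flow}
 \frac{\pt}{\pt t}\varphi=\Delta_\varphi\varphi,\qquad d\varphi=0,\qquad \varphi(0)=\varphi_0 .
\end{equation}
Bryant and Xu \cite{BX} proved short-time existence and uniqueness. Lotay and Wei obtained derivative estimates \cite{LW1} and real analyticity at positive times \cite{LW3}. The central problem, emphasised in \cite{LW3}, is to identify initial data for which the flow exists forever and has a torsion-free limit.

This is known near a torsion-free structure, by Lotay--Wei \cite{LW2}; see also Li--Li \cite{LL}. The convergence theorems for large data that we know of rely on an exact reduction of the equation. Huang--Wang--Yao \cite{HWY} and Fine--He--Yao \cite{FHY} treat structures on $T^7$ depending on one variable, and Picard--Suan \cite{PS} treat K\"ahler data on Calabi--Yau manifolds.

Donaldson \cite{Don1} (see also \cite{Don2}) proposed a different, asymptotic reduction. If $M$ is fibred by small coassociative K3 surfaces, a closed $\GG_2$ structure should be described by a spacelike map from the base to $H^2(K3,\R)=\R^{3,19}$, and the Laplacian flow by a flow of mean curvature type. To our knowledge this description of the flow has remained formal. We prove it for fibrations $T^3\times K3\to T^3$, solve the limiting flow globally, and deduce convergence results for \eqref{flow}.

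Let $B=\R^3/\Z^3$, with coordinates $X^i$. A \emph{positive section} is a spacelike immersion $h:\R^3\to\R^{3,m}$ whose derivative is $\Z^3$-periodic. It induces a metric $k$ on $B$, with analyst's Laplacian $\Delta$. Its mean curvature vector is $H=\Delta h$, and we put $|H|^2=-\langle H,H\rangle\geq0$. For a positive function $w$ on $B$ we write $\lambda=w^3\vol_k$; the fibres will have volume proportional to $w^{-2}$. The limiting system, which we call the \emph{adiabatic flow}, is
\begin{equation}\label{ad}
 \frac{\pt h}{\pt t}=w^{-2}H,\qquad
 \frac{\pt w}{\pt t}=w^{-2}\Big(\Delta w-\frac13|H|^2w\Big).
\end{equation}

\begin{thm}\label{thm-ad}
For every smooth positive section in $\R^{3,m}$ and every smooth $w>0$, the adiabatic flow has a unique smooth solution for all $t\geq0$. It converges exponentially in $C^\infty$ to a pair $(h_\infty,w_\infty)$, where $h_\infty$ parametrises an affine spacelike $3$-plane and $w_\infty$ is a positive constant.
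\end{thm}

With $w$ held constant, the first equation in \eqref{ad} is spacelike mean curvature flow. That flow was studied by Ecker \cite{Ecker} and Li--Salavessa \cite{LS}, and by Lambert--Lotay \cite{LaL}, who applied it to semi-flat coassociative fibrations. The second equation shows that $w$ cannot remain constant in space unless $|H|$ does. The coupling matters, because it destroys the usual maximum principle for the slope of $h$.

We call a closed $\GG_2$ structure on $B\times T^4$ \emph{semi-flat} if it is invariant under the translations of $T^4$ and under $-1:T^4\to T^4$ (compare Baraglia \cite{Bar}). We impose no condition on the fibre volume. For these structures \eqref{flow} is equivalent to \eqref{ad} with $m=3$.

\begin{corr}\label{cor-flat}
The Laplacian flow starting at any semi-flat closed $\GG_2$ structure on $T^7$ exists for all time and converges exponentially to a flat torsion-free $\GG_2$ structure.
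\end{corr}

Now let $K$ be the K3 manifold and $M=B\times K$. On $H^2(K,\R)=\R^{3,19}$ we use the form $\langle a,b\rangle=\frac12\int_Ka\wedge b$. A \emph{hyperk\"ahler triple} consists of closed $2$-forms $\omega_1,\omega_2,\omega_3$ with $\omega_i\wedge\omega_j=2k_{ij}\,o$, where $(k_{ij})$ is a constant positive definite matrix and $o$ is a volume form of total volume one.

Let $\Omega$ be a closed $3$-form on $M$ which vanishes on the fibres, and such that the forms $\pt_i\lrcorner\Omega$ restrict to a hyperk\"ahler triple on each fibre. Their classes are then $\pt_ih$ for a positive section $h$. We orient $B$ so that the triples are oriented as in \eqref{model} below. For any volume form $\lambda$ on $B$ and all small $\ep>0$,
\begin{equation}\label{data}
 \varphi_\ep=\lambda+\ep^2\Omega
\end{equation}
is a closed $\GG_2$ structure whose fibres are coassociative and have diameter comparable to $\ep$. In general $\varphi_\ep$ has no symmetry, and its torsion does not tend to zero with $\ep$. Let $\varphi_\ep(t)$ be its Laplacian flow, and let $(h(t),\lambda(t))$, $t\in[0,\infty]$, be given by Theorem \ref{thm-ad}.

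A \emph{root} is an integral class $\delta$ with self-intersection $-2$. We say that $h(t)$ \emph{meets a wall} if one of its tangent planes is orthogonal to a root. This does not happen at $t=0$. Our main result is the following.

\begin{thm}\label{thm-main}
Let $\Omega$ and $\lambda$ be as above.
\begin{itemize}
\item[(a)] Suppose that $h(t)$ meets no wall for $t\in[0,t_1]$, where $t_1<\infty$. Then for all small $\ep$ the flow $\varphi_\ep(t)$ exists on $[0,t_1]$. There are hyperk\"ahler triples $\omega_i(X,t)$ in the classes $\pt_ih(X,t)$, and diffeomorphisms $F_{\ep,t}$ of $M$, such that
\begin{equation}\label{main-est}
 \Big|\nabla^j\Big(F_{\ep,t}^*\varphi_\ep(t)-\lambda(t)-\ep^2\sum dX^i\wedge\omega_i(t)\Big)\Big|\leq C_j\ep^{1-j}
\end{equation}
for all $j\geq0$, with respect to the metric of $\varphi_\ep$.
\item[(b)] Suppose that $h(t)$ meets no wall for $t\in[0,\infty]$. Then for all small $\ep$ the flow $\varphi_\ep(t)$ exists for all time, satisfies \eqref{main-est} uniformly in $t$, and converges exponentially to a torsion-free $\GG_2$ structure.
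\item[(c)] Suppose that $h(t)$ first meets a wall at $t_*\in(0,\infty]$. Then the supremum of $\ep^2|Rm|$ along $\varphi_\ep(t)$, for $t<t_*$, tends to infinity as $\ep\to0$.
\end{itemize}
\end{thm}

The hypothesis of (b) holds for arbitrarily large data.

\begin{corr}\label{cor-ex}
The hypothesis of Theorem \ref{thm-main}(b) is a $C^\infty$-open condition on $(h,\lambda)$. It holds if the initial section has planar image, whatever $\lambda$ is. It also holds if $dh$ and $\lambda$ initially depend only on $X^1$.
\end{corr}

Case (c) also occurs; see Remark \ref{rem-wall}. We do not prove that a singularity forms in that case for fixed $\ep$. Nor do we treat singular fibres, which are needed to reach holonomy equal to $\GG_2$.

The key to Theorem \ref{thm-ad} is a new maximum principle for the slope of $h$ divided by $w$. It gives uniform parabolicity, and it supplies enough subsolutions for a Liouville theorem. For Theorem \ref{thm-main} we construct approximate solutions to every order in $\ep$, including an initial layer, and close with an energy estimate. This is the scheme used for phase interfaces by de Mottoni--Schatzman \cite{dMS}. The estimate is uniform in $\ep$ because the gauge-fixed linearisation is the Hodge Laplacian up to torsion terms, so the large curvature of the fibres does not enter.

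\section{Preliminaries}

We use the conventions of \cite{Bryant,LW3}. For a $\GG_2$ structure $\varphi$ let $\Theta(\varphi)=*_\varphi\varphi$ and
\[
 \tau(\varphi)=d^*\varphi=-*_\varphi d\,\Theta(\varphi).
\]
If $\varphi$ is closed, then $\Delta_\varphi\varphi=d\tau$ and the torsion tensor is $T=-\frac12\tau$. For any vector fields $Y(t)$, a closed solution of
\begin{equation}\label{gauged}
 \pt_t\varphi=d\big(\tau(\varphi)+Y\lrcorner\varphi\big)
\end{equation}
becomes a Laplacian flow after pulling back by the flow of $-Y$.

\subsection{The linearised operator}
Write a $3$-form as $\sigma=f\varphi+*(Z\wedge\varphi)+\pi_{27}\sigma$, where $f$ is a function and $Z=Z(\sigma)$ is a $1$-form. Define a vector field $W(\sigma)$ by
\[
 W(\sigma)\lrcorner\varphi=\tfrac73\nabla f\lrcorner\varphi+6\pi_7dZ .
\]
The next lemma is a form of the gauge fixing in \cite{BX}.

\begin{lem}\label{lem-lin}
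The derivative $\cP$ of $\tau$ at $\varphi$ satisfies
\begin{equation}\label{lin}
 \cP\sigma+W(\sigma)\lrcorner\varphi-2\,dZ(\sigma)=-d^*\sigma+T*\sigma ,
\end{equation}
where $T*\sigma$ is algebraic and bilinear. In particular, if $\varphi$ is torsion-free and $\gamma$ is a $2$-form, then with $Y_\gamma=W(d\gamma)$ and $\alpha_\gamma=-2Z(d\gamma)-d^*\gamma$ we have
\begin{equation}\label{lin2}
 \cP d\gamma+Y_\gamma\lrcorner\varphi+d\alpha_\gamma=-\Delta_\varphi\gamma .
\end{equation}
\end{lem}

\proof
The derivative of $\Theta$ is $\Theta'=*(\frac43\pi_1+\pi_7-\pi_{27})$; see \cite[\S10.3]{Joyce}. Hence, up to terms $T*\sigma$,
\[
 \cP\sigma=-d^*\sigma+\tfrac73d^*(f\varphi)+2\,d^*{*}(Z\wedge\varphi).
\]
Up to such terms again, $d^*(f\varphi)=-\nabla f\lrcorner\varphi$ and
\[
 d^*{*}(Z\wedge\varphi)=-{*}(dZ\wedge\varphi)=dZ-3\pi_7dZ.
\]
This gives \eqref{lin}, and \eqref{lin2} is the case $\sigma=d\gamma$.
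\endproof

\subsection{Semi-flat structures}\label{sec-sf}
A semi-flat closed $\GG_2$ structure has the form $\varphi=\lambda+dh$. Here $h$ is a positive section with values in the constant $2$-forms on $T^4$, which form a copy of $\R^{3,3}$. Put $V=w^{-2}$ and $g=V^{-1}k$, so that $\lambda=\vol_g$. In an oriented $g$-orthonormal frame,
\begin{equation}\label{model}
 \varphi=e^{123}+\sum e^i\wedge dh(e_i),
\end{equation}
where $dh(e_1)=e^{45}+e^{67}$, $dh(e_2)=e^{46}-e^{57}$ and $dh(e_3)=-e^{47}-e^{56}$ for a flat metric of volume $V$ on the fibre.

It follows that $\Theta(\varphi)=Vo+*_gdh$ and $d\Theta(\varphi)=dV\wedge o+\lambda\wedge\Delta_gh$. Since $g$ is conformal to $k$,
\[
 \Delta_gh=VH-\tfrac12dh(\nabla^g\log V).
\]
The first term is anti-self-dual on the fibre and the second is self-dual. Therefore
\begin{equation}\label{tau-sf}
 \tau=-*_gd\log V+\tfrac12dh(\nabla^g\log V)+VH .
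\end{equation}
With $Y=-\frac12\nabla^g\log V$ we obtain
\begin{equation}\label{flux}
 \tau+Y\lrcorner\varphi=3*_gd\log w+VH .
\end{equation}
So \eqref{gauged} holds if $\pt_th=VH$ and $\pt_t\lambda=3(\Delta_g\log w)\lambda$. The first equation gives $\pt_t\vol_k=V|H|^2\vol_k$, and $\Delta_g\log w=Vw^{-1}\Delta w$. Hence these two equations are exactly \eqref{ad}.

\section{The adiabatic flow}\label{sec-ad}

In this section we prove Theorem \ref{thm-ad}. We may assume that $m\geq3$. Put $L=\pt_t-V\Delta$, so that \eqref{ad} reads
\begin{equation}\label{L}
 Lh=0,\qquad Lw=-\tfrac13V|H|^2w .
\end{equation}

\subsection{A maximum principle}
For a positive $3$-plane $\Pi\subset\R^{3,m}$, let $J_\Pi$ be the Jacobian of the orthogonal projection from the tangent plane of $h$ to $\Pi$. Then $J_\Pi\geq1$, with equality exactly where the two planes coincide. Define
\[
 N_\Pi=J_\Pi/w .
\]

\begin{prop}\label{prop-max}
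Along any solution of \eqref{ad}, and for any $\Pi$,
\[
 L\log N_\Pi\leq5VJ_\Pi^2\,|\nabla\log N_\Pi|^2 .
\]
In particular, $L(N_\Pi^q)\leq0$ wherever $q\geq5J_\Pi^2$.
\end{prop}

\proof
We drop the subscript $\Pi$ and compute at one point. By the singular value decomposition there are an orthonormal tangent frame $e_l$, orthonormal timelike normals $\xi_l$, and an orthonormal basis of $\Pi$ of the form
\[
 n_l=\cosh\theta_l\,e_l+\sinh\theta_l\,\xi_l,\qquad l=1,2,3 .
\]
Let $A$ be the second fundamental form and $\mathring A$ its trace-free part. Norms of normal vectors are taken to be positive. Put
\[
 a^l_{ij}=\tanh\theta_l\,\langle A_{ij},\xi_l\rangle,\qquad
 \eta_l=\sum_ia^l_{ii},\qquad p_j=\sum_ia^i_{ij}.
\]
The functions $\nu_l=\langle h,n_l\rangle$ satisfy $L\nu_l=0$ and $J=|\det(\nabla_i\nu_l)|$. At our point $\nabla\nu_l=\cosh\theta_l\,e_l$ and $\nabla^2\nu_l=\cosh\theta_l\,a^l$. Thus $\nabla\log J=p$ and
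\[
 \Delta\log J=\sum_l\frac{(\Delta\, d\nu_l)(e_l)}{\cosh\theta_l}-\sum_{i,j,l}a^l_{ji}a^i_{jl},
\]
where $\Delta$ acts on $1$-forms as the rough Laplacian.

For the time derivative we have
\[
 \pt_td\nu_l=(\Delta\nu_l)\,dV+V\big(\Delta\, d\nu_l-Rc(\nabla\nu_l)\big),\qquad \pt_t\vol_k=V|H|^2\vol_k .
\]
By the Gauss equation, the scalar curvature of $k$ is $|A|^2-|H|^2$. Writing $y=\nabla\log w$, we deduce that
\begin{equation}\label{LJ}
 V^{-1}L\log J=-2\,y\cdot\eta-|A|^2+\sum a^l_{ji}a^i_{jl}.
\end{equation}
By \eqref{L}, $V^{-1}L\log w=|y|^2-\frac13|H|^2$. Subtracting gives
\begin{equation}\label{LN}
 V^{-1}L\log N=-2\,y\cdot\eta-|y|^2-|\mathring A|^2+\sum a^l_{ji}a^i_{jl}.
\end{equation}

We need two algebraic inequalities. Since $\tanh^2\theta_l\leq1-J^{-2}$,
\[
 |\mathring A|^2\geq J^{-2}|\mathring A|^2+|a|^2-\tfrac13|\eta|^2 .
\]
Next, $c_{jil}=a^l_{ji}-a^i_{jl}$ is skew in $i,l$ and satisfies $\sum_jc_{jjl}=\eta_l-p_l$. So
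\[
 |a|^2-\sum a^l_{ji}a^i_{jl}=\frac12\sum c_{jil}^2\geq\sum_l\sum_{j\neq l}c_{jjl}^2\geq\frac12|\eta-p|^2 .
\]
Insert both into \eqref{LN}, and substitute $y=p-z$, where $z=\nabla\log N$. The terms without $z$ form a perfect square:
\begin{align*}
 V^{-1}L\log N&\leq-J^{-2}|\mathring A|^2-2(p-z)\cdot\eta-|p-z|^2+\tfrac13|\eta|^2-\tfrac12|\eta-p|^2\\
 &=-J^{-2}|\mathring A|^2-\tfrac16|\eta+3p|^2+2z\cdot(\eta+p)-|z|^2 .
\end{align*}
Finally, $\eta+p=\frac23(\eta+3p)-(p-\frac13\eta)$ and $|p-\frac13\eta|\leq\sqrt3\,|\mathring A|$. Hence
\[
 2z\cdot(\eta+p)\leq\tfrac16|\eta+3p|^2+\tfrac83|z|^2+J^{-2}|\mathring A|^2+3J^2|z|^2,
\]
which proves the first claim. The second follows from the identity $L(N^q)=qN^q(L\log N-qV|z|^2)$.
\endproof

\subsection{Graph coordinates}
Write a positive section as $h=\bar h+(\text{periodic})$, with $\bar h$ linear. The metric $k$ is complete on $\R^3$, and projection to a positive $3$-plane does not decrease lengths. The projection is therefore a covering map, hence a diffeomorphism. By periodicity the image of $h$ is an entire graph with Lipschitz constant less than one, so $\bar h$ is spacelike.

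Projecting to the image of $\bar h$, we find that after a diffeomorphism of $B$ we have $h=\bar h+u$, where $u$ is periodic and orthogonal to that image. The new coordinates are linear functions of $h$, so $L$ annihilates them. Using them at each time gives
\[
 L=\pt_t-g^{ij}\pt_i\pt_j,\qquad g^{ij}=w^{-2}k^{ij}.
\]
Thus \eqref{ad} is equivalent, up to diffeomorphisms of $B$, to
\begin{equation}\label{graph}
 \pt_tu=g^{ij}\pt_i\pt_ju,\qquad \pt_tw=g^{ij}\pt_i\pt_jw-\tfrac13w^{-1}|H|^2 .
\end{equation}
Short-time existence and uniqueness follow from the usual contraction argument in the parabolic H\"older spaces $C^{3+\alpha}\times C^{2+\alpha}$.

The pair $S=(\pt u,w)$ satisfies a system of the form
\begin{equation}\label{diag}
 \pt_tS=g^{ij}(S)\,\pt_i\pt_jS+Q(S)(\pt S,\pt S).
\end{equation}
By \eqref{L} and Proposition \ref{prop-max}, $\max w$ and $\max N_\Pi$ are non-increasing. Therefore
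\begin{equation}\label{C0}
 \frac1{\max N_\Pi(0)}\leq w\leq\max w(0),\qquad J_\Pi\leq\max N_\Pi(0)\cdot\max w(0).
\end{equation}
So $S$ stays in a fixed compact set $\mathcal K$ of spacelike slopes and positive values of $w$, on which $L$ is uniformly parabolic.

\subsection{A Liouville theorem}
The range of $S$ need not be small, so \eqref{C0} alone gives no regularity for \eqref{diag}. We combine our subsolutions with the weak Harnack inequality, in the manner of Caffarelli \cite{Caf}.

\begin{lem}\label{lem-liou}
If $(u,w)$ is a smooth solution of \eqref{graph} on $\R^3\times(-\infty,0]$ and $S$ takes values in $\mathcal K$, then $S$ is constant.
\end{lem}

\proof
Let $f$ be bounded with $Lf\leq0$. Apply the Krylov--Safonov weak Harnack inequality \cite[Chapter VII]{Lieb} to the non-negative supersolution $\sup f-f$. For some $\kappa>0$, the average of $(\sup f-f)^\kappa$ over $B_R\times(-2R^2,-R^2)$ is at most
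\[
 C\inf_{B_R\times(-R^2/2,0]}(\sup f-f)^\kappa,
\]
which tends to zero as $R\to\infty$. Consequently, for any finite collection of bounded subsolutions, there are points at which all of them are arbitrarily close to their suprema.

Apply this to $w$ and to suitable powers of $N_\Pi$, with $\Pi$ ranging over a countable dense set. These are all continuous functions of $S$. By compactness of $\mathcal K$, there is a pair $(\Pi_0,w_0)$, consisting of a positive $3$-plane and a positive number, at which each of these functions equals its supremum over the solution. By continuity in $\Pi$, the same holds for every $N_\Pi$.

Taking $\Pi=\Pi_0$, we get $w\leq w_0$ and $J_{\Pi_0}/w\leq1/w_0$ everywhere. Since $J_{\Pi_0}\geq1$, this forces $w\equiv w_0$ and $J_{\Pi_0}\equiv1$.
\endproof

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm-ad}]
If $|\pt S|$ is bounded on a parabolic cylinder, then each component of $S$ solves a scalar uniformly parabolic equation with bounded right-hand side. The Krylov--Safonov, $W^{2,p}$ and Schauder estimates then bound all derivatives of $S$ on a smaller cylinder.

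Suppose that $|\pt S|$ is unbounded on the maximal interval of existence. Choose $(X_j,t_j)$ with
\[
 R_j=|\pt S|(X_j,t_j)=\max_{B\times[0,t_j]}|\pt S|\to\infty .
\]
Rescale parabolically by $R_j$ about these points, subtracting a constant from $u$, multiplying it by $R_j$, and leaving the values of $w$ unchanged. This preserves \eqref{graph}. A subsequence converges smoothly to a solution as in Lemma \ref{lem-liou} with $|\pt S|(0,0)=1$, a contradiction. So the solution exists for all time, and all derivatives of $S$ are uniformly bounded.

The Harnack inequality on $B$ gives $\vartheta<1$ such that $\osc f(t+1)\leq\vartheta\osc f(t)$ whenever $Lf=0$. Thus $\osc u$ decays exponentially. By interpolation so do all derivatives of $u$, and hence so does $H$. The second equation in \eqref{graph} now gives
\[
 \osc w(t+1)\leq\vartheta\osc w(t)+Ce^{-ct},
\]
so all derivatives of $w$ decay exponentially too. Hence $u$ and $w$ converge to constants. The vector field relating \eqref{graph} to \eqref{ad} decays exponentially in $C^\infty$, so its flow also converges.
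\end{proof}

Corollary \ref{cor-flat} follows from \S\ref{sec-sf}, because the vector field $Y$ in \eqref{flux} decays exponentially.

\section{Approximate solutions}\label{sec-app}

We now assume the hypothesis of Theorem \ref{thm-main}(a) or (b), and let $I=[0,t_1]$ or $I=[0,\infty)$ accordingly. We work in the graph coordinates \eqref{graph}. A smooth family over $B\times I$ is called \emph{decaying} if it and all its derivatives are $O(e^{-ct})$ for some $c>0$. In case (a) this is no restriction.

\subsection{The leading term}
Let $\mathcal M\subset H^2(K,\R)^3$ be the open set of triples spanning a positive $3$-plane orthogonal to no root. We use the Torelli and surjectivity theorems for K3 surfaces, together with Yau's theorem, in the following form (see \cite[\S12.K]{Besse}, \cite[Chapter 7]{Huy}). There is a smooth bundle of marked K3 manifolds over $\mathcal M$, carrying on each fibre a hyperk\"ahler triple with the given classes. Every smooth family of marked hyperk\"ahler triples is pulled back from it in a unique way.

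Choose a connection on this bundle, and transport the initial triples along the paths $t\mapsto(\pt_ih(X,t))$. This gives hyperk\"ahler triples $\omega_i(X,t)$ on $K$. In case (b) they converge exponentially to a family with constant classes $\pt_i\bar h$. After applying one fibre-preserving diffeomorphism of $M$ to all the data, we may assume that this limit is a fixed triple $\bar\omega_i$. In case (a), let $\bar\omega_i$ be any closed representatives of $\pt_i\bar h$. In both cases $\omega_i-\bar\omega_i$ is decaying.

We rescale by $x=X/\ep$ and $s=t/\ep^2$, and work on $M_\ep=(\R^3/\ep^{-1}\Z^3)\times K$. The forms $\ep^{-3}\varphi_\ep(\ep^2s)$ solve the Laplacian flow in the time $s$. Let $\cA^p$ be the space of $\R^3$-invariant $p$-forms on $\R^3\times K$. A map $B\to\cA^p$ defines a form on $M_\ep$, on which
\[
 d=d_K+\ep D,\qquad D=\sum dx^i\wedge\frac{\pt}{\pt X^i}.
\]
Write $\cH^p$ for the cohomology of $(\cA^\bullet,d_K)$. Since $b_1(K)=0$, we have $\cH^2=\Lambda^2(\R^3)^*\oplus H^2(K,\R)$. Fix a linear choice $\iota$ of closed representatives on $K$, and a linear right inverse $\mathsf G$ of $d_K$ on exact forms. Both may be defined by a fixed metric $g_K$.

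For each $(X,t)$, the form
\[
 \Phi=\lambda_{123}\,dx^{123}+\sum dx^i\wedge\omega_i\in\cA^3
\]
is a torsion-free $\GG_2$ structure on $\R^3\times K$. We write $\Delta_K$ and $\cP_K$ for its operators $\Delta_\Phi$ and $\cP$ acting on $\cA^\bullet$. We write $[\,\cdot\,]$ for the harmonic projection to $\cH^\bullet$, and $\hat b$ for the harmonic representative of a class $b$. The operators $*$, $\pi_l$ and $\Theta'$ of $\Phi$ preserve harmonic forms.

The computation of \eqref{tau-sf} used only the algebra of harmonic forms on the fibre. For K3 fibres it shows that $-{*}[D\Theta(\Phi)]$ equals the right-hand side of \eqref{tau-sf}. Let $\bar\lambda$ be the mean of $\lambda_{123}$. By \eqref{flux}, there are then a decaying vector field $Y_1$ on $B$ and $2$-forms $\ell(t)$ on $B$ such that $D\ell=(\lambda_{123}-\bar\lambda)dx^{123}$ and
\begin{equation}\label{order1}
 \pt_t(\ell+u)=-{*}[D\Theta(\Phi)]+[Y_1\lrcorner\Phi].
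\end{equation}
Indeed, $Y_1$ is the sum of $-\frac12\nabla^g\log V$ and the field which maintains graph coordinates, and \eqref{order1} defines $\ell(t)$ from $\ell(0)$. Put
\[
 \bar\varphi_0=\bar\lambda\,dx^{123}+\sum dx^i\wedge\bar\omega_i,\qquad
 \beta_{-1}=\ell+\iota u,\qquad
 \beta_0=\mathsf G(\Phi-\bar\varphi_0-D\beta_{-1}).
\]
Then $\beta_0$ is decaying, and $\bar\varphi_0+d(\ep^{-1}\beta_{-1}+\beta_0)=\Phi+\ep D\beta_0$.

At $t=0$, the initial form $\ep^{-3}\varphi_\ep$ differs from this by a closed form $\ep\zeta_1+\ep^2\zeta_2$. Here $\zeta_1$ has two base legs and one fibre leg, and $\zeta_2$ has three base legs. Since $d_K\zeta_1=0$ and $b_1(K)=0$, we have $\zeta_1=d_K\beta'$. Then $\zeta_2-D\beta'$ is constant along the fibres, so it equals $c_0\,dx^{123}+D\beta''$ for a constant $c_0$ and a $2$-form $\beta''$ on $B$. Thus
\begin{equation}\label{init}
 \ep^{-3}\varphi_\ep=\bar\varphi+d\beta^{\rm in},\qquad
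 \beta^{\rm in}=(\ep^{-1}\beta_{-1}+\beta_0)|_{t=0}+\ep(\beta'+\beta''),
\end{equation}
where $\bar\varphi=\bar\varphi_0+c_0\ep^2dx^{123}$. In case (b), $\bar\varphi$ is torsion-free.

\subsection{Corrections of every order}
In the next statement, norms and derivatives refer to $dx^2+g_K$.

\begin{prop}\label{prop-app}
For every $n$ there is $c>0$ such that, for all small $\ep$, there are closed $\GG_2$ structures $\hat\varphi(s)$, vector fields $\hat Y(s)$ and $2$-forms $\cR(s)$ on $M_\ep$, for $\ep^2s\in I$, with
\[
 \pt_s\hat\varphi=d\big(\tau(\hat\varphi)+\hat Y\lrcorner\hat\varphi+\cR\big).
\]
Writing $\chi=e^{-c\ep^2s}$, they satisfy, for all $j$,
\begin{gather*}
 |\nabla^j(\hat\varphi-\Phi)|\leq C_j\ep,\qquad
 |\nabla^j\tau(\hat\varphi)|+|\nabla^j\hat Y|\leq C_j\ep\chi,\\
 |\nabla^j\pt_s\hat\varphi|\leq C_j(\ep^2\chi+\ep e^{-cs}),\qquad
 |\nabla^j\cR|\leq C_j\ep^n\chi .
\end{gather*}
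The form $\ep^{-3}\varphi_\ep-\hat\varphi(0)$ is exact and is $O(\ep^n)$ in every $C^j$ norm. In case (b) we also have $|\nabla^j(\hat\varphi-\bar\varphi)|\leq C_j\chi$.
\end{prop}

\proof
We seek $\hat\varphi=\bar\varphi+d\beta$, a vector field $\hat Y$ and a $1$-form $\alpha$. Define the \emph{residual} and the \emph{mismatch} by
\[
 \cR=\pt_s\beta-\tau(\hat\varphi)-\hat Y\lrcorner\hat\varphi-d\alpha,\qquad \mu=\beta|_{s=0}-\beta^{\rm in}.
\]
Each of $\beta,\hat Y,\alpha$ will be a finite sum of powers of $\ep$ times coefficients of two kinds. \emph{Outer} coefficients depend on $(X,t)$. \emph{Layer} coefficients depend on $(X,s)$, decay exponentially in $s$ with all derivatives, and occur only with positive powers of $\ep$. The outer coefficients of $\hat\varphi-\bar\varphi$, $\pt_t\beta$, $\hat Y$ and $\alpha$ will all be decaying.

The \emph{outer residual} is the residual of the outer terms alone. It is a smooth function of $(\ep,X,t)$, and it is decaying together with its $\ep$-derivatives. In case (b) this uses $\tau(\bar\varphi)=0$. The rest of $\cR$ is the \emph{layer residual}. After substituting $t=\ep^2s$, it is smooth in $\ep$ and decays exponentially in $s$ together with all its derivatives. By Taylor's theorem, it suffices to make the Taylor coefficients in $\ep$ of both residuals, and of $\mu$, vanish up to order $n$. We use three kinds of correction.

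\smallskip
\emph{Fibre correction.} Suppose the outer residual is $\ep^jr+O(\ep^{j+1})$, where $j\geq1$ and $[r]=0$. Let $\gamma=-\Delta_K^{-1}r$, and compute $Y_\gamma,\alpha_\gamma$ on $\R^3\times K$ at each fixed $(X,t)$. Add $\ep^j(\gamma,Y_\gamma,\alpha_\gamma)$ to $(\beta,\hat Y,\alpha)$. By \eqref{lin2} this adds $\Delta_K\gamma$ to $r$, so the outer residual becomes $O(\ep^{j+1})$. The mismatch and the layer residual change by $O(\ep^j)$.

\smallskip
\emph{Base correction.} Suppose the outer residual is $\ep^jr+O(\ep^{j+1})$, where $j\geq2$. For $b:B\times I\to\cH^2$, put $\xi=\widehat{Db}$ and $\kappa=\mathsf G(\xi-D\hat b)$. Adding $\ep^{j-2}\hat b+\ep^{j-1}\kappa$ to $\beta$ changes $\hat\varphi$ by $\ep^{j-1}\xi+\ep^jD\kappa$.

The form $\Theta'\xi$ is harmonic. So the outer part of $d\Theta(\hat\varphi)$ changes by
\[
 \ep^j\big(D\Theta'\xi+d_K(\cdots)\big)+O(\ep^{j+1}).
\]
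For $j=2$ the omitted term is nonlinear in $b$, but it has no harmonic part. The other changes in $\tau(\hat\varphi)+\hat Y\lrcorner\hat\varphi$ at order $\ep^j$ come from varying the Hodge star in front of $d\Theta(\hat\varphi)$, and from $\hat Y\lrcorner\xi$. They are linear in $Db$ with decaying coefficients. Hence $[r]$ changes by
\begin{equation}\label{change}
 \pt_tb+{*}D[\Theta'\xi]+(\text{decaying coefficients})\cdot Db .
\end{equation}

To make this expression parabolic, freeze $\Phi$ at $(X,t)$ and apply \eqref{lin2} on $\R^3\times K$ to a fibrewise harmonic form $\gamma=\hat b(x)$. Then $Y_\gamma$ and $\alpha_\gamma$ are fibrewise harmonic. As $b_1(K)=0$, they are a vector field and a $1$-form on the base. They are given by linear formulae in the second and first derivatives of $b$, respectively.

Let $Y_b,\alpha_b$ be given by the same formulae, with coefficients now depending on $(X,t)$. Add $\ep^jY_b$ to $\hat Y$ and $\ep^{j-1}\alpha_b$ to $\alpha$. The derivatives of these coefficients are decaying. So by \eqref{lin2} and \eqref{change}, the total change in $[r]$ is
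\[
 \pt_tb-g^{il}\pt_i\pt_lb+P^i\pt_ib,
\]
where the $P^i$ are decaying matrices.

We set this equal to $-[r]$ and solve on $B\times I$, with any prescribed initial value $b(0)$. In case (b), this linear system is a constant coefficient heat equation up to decaying coefficients and a decaying source, and it has no zeroth order term. Energy estimates for the derivatives of $b$, with the Poincar\'e inequality on $B$, show that $b$ is a constant plus a decaying term. So the decay conditions are preserved, and we have arranged $[r]=0$. The mismatch changes by $\ep^{j-2}\hat b(0)+O(\ep^{j-1})$, and the layer residual by $O(\ep^{j-1})$.

\smallskip
\emph{Layer correction.} Suppose the layer residual is $\ep^jr+O(\ep^{j+1})$ and $\mu=\ep^j\mu_j+O(\ep^{j+1})$, where $j\geq1$. Using the operators of $\Phi(X,0)$, solve
\[
 \pt_s\gamma+\Delta_K\gamma=-r .
\]
For the non-harmonic part of $\gamma$, take as initial value the non-harmonic part of $-\mu_j$. For the harmonic part, take $[\gamma](s)=\int_s^\infty[r]$. Then $\gamma$ is a layer coefficient, and we add $\ep^j(\gamma,Y_\gamma,\alpha_\gamma)$. By \eqref{lin2} the layer residual becomes $O(\ep^{j+1})$. The coefficient $\mu_j$ becomes harmonic, and the outer residual is unchanged.

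\smallskip
\emph{The induction.} Start with $\beta=\ep^{-1}\beta_{-1}+\beta_0$, $\hat Y=\ep Y_1$ and $\alpha=0$. The residual is $\ep r+O(\ep^2)$, where
\[
 r=\pt_t\beta_{-1}+{*}\big(D\Theta(\Phi)+d_K\Theta'D\beta_0\big)-Y_1\lrcorner\Phi .
\]
By \eqref{order1}, $[r]=0$. After a fibre correction the outer residual is $O(\ep^2)$. There is no layer residual, and $\mu=O(\ep)$ by \eqref{init}. Now make a base correction with $j=2$ and $b(0)=0$, followed by a fibre correction. We reach the following situation with $j=3$:
\begin{center}
 the outer residual is $O(\ep^j)$, and the layer residual and $\mu$ are $O(\ep^{j-2})$.
\end{center}
Given this for some $j\geq3$, first make a layer correction of order $j-2$. Then make a base correction, choosing $b(0)$ to cancel the remaining harmonic coefficient $\mu_{j-2}$. Finally make a fibre correction. This gives the same situation for $j+1$. We stop at $j=n+2$, and the stated estimates follow from the form of the expansion.
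\endproof

\section{Convergence of the Laplacian flow}

\subsection{The energy estimate}
Take $\hat\varphi$ from Proposition \ref{prop-app} with $n=8$. All operators in this subsection are those of $\hat\varphi(s)$, whose metrics have uniformly bounded geometry. Constants are independent of $\ep$, and $\|\cdot\|$ is the $L^2$ norm.

We look for a solution $\hat\varphi+\sigma$ of \eqref{gauged} with $Y=\hat Y+W(\sigma)$ and $\sigma(0)=\ep^{-3}\varphi_\ep-\hat\varphi(0)$. By \eqref{lin}, for closed $\sigma$ the equation is
\begin{equation}\label{sigma}
 \pt_s\sigma=-\Delta_{\hat\varphi}\sigma+d\big(\mathcal Q(\sigma,\nabla\sigma)-\cR\big).
\end{equation}
Here $\mathcal Q$ is smooth in $\sigma$ and affine in $\nabla\sigma$, and for small $\sigma$
\begin{equation}\label{Q}
 |\mathcal Q|\leq C\ep\chi|\sigma|+C|\sigma||\nabla\sigma| .
\end{equation}

For arbitrary small $3$-forms $\sigma$, \eqref{sigma} is a strongly parabolic quasilinear system. It therefore has a solution, which continues as long as $\sigma$ remains small in $C^3$. The form $d\sigma$ solves the Hodge heat equation with zero initial value, so $\sigma$ stays closed. Then \eqref{sigma} shows that $\sigma$ stays exact.

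\begin{lem}\label{lem-en}
For small $\ep$, the solution of \eqref{sigma} exists for all $\ep^2s\in I$. There is $c>0$ such that $\|\sigma\|_{C^j}\leq C_j\ep^4e^{-c\ep^2s}$ for all $j$.
\end{lem}

\proof
The non-zero spectrum of the Hodge Laplacian of $dx^2+g_K$ on $M_\ep$ is bounded below by $c\ep^2$. So $\sigma=d\gamma$ with $\|\gamma\|\leq C\ep^{-1}\|\sigma\|$. This remains true for the uniformly equivalent metric of $\hat\varphi$. Since $\|\sigma\|^2=\langle d^*\sigma,\gamma\rangle_{L^2}$, we obtain
\begin{equation}\label{gap}
 \|d^*\sigma\|^2\geq c\ep^2\|\sigma\|^2 .
\end{equation}

Consider the maximal interval on which $\|\sigma\|_{C^3}\leq\ep^2$. Pair \eqref{sigma} with $\sigma$ and integrate by parts. Using \eqref{Q}, \eqref{gap} and $\operatorname{Vol}(M_\ep)\leq C\ep^{-3}$, we find
\begin{align*}
 \frac d{ds}\|\sigma\|^2
 &\leq-\|d^*\sigma\|^2+2\|\mathcal Q\|^2+2\|\cR\|^2+C\sup|\pt_s\hat\varphi|\,\|\sigma\|^2\\
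 &\leq\big(-c\ep^2+C\ep^4+C\ep^2\chi+C\ep e^{-cs}\big)\|\sigma\|^2+C\ep^{13}\chi^2 .
\end{align*}
The integral of $\ep^2\chi+\ep e^{-cs}$ over $[0,\infty)$ is bounded independently of $\ep$. Also $\|\sigma(0)\|^2\leq C\ep^{13}$. Gronwall's inequality gives $\|\sigma\|\leq C\ep^5e^{-c\ep^2s}$, with a smaller $c$.

On the same interval, local Schauder estimates for \eqref{sigma} bound every $C^j$ norm of $\sigma$ independently of $\ep$. Interpolating on unit balls between these bounds and the $L^2$ bound gives the stated estimate. For small $\ep$ it is stronger than $\|\sigma\|_{C^3}\leq\ep^2$, so the interval is the whole of $\ep^{-2}I$.
\endproof

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Pull back $\hat\varphi+\sigma$ by the flow of $-\hat Y-W(\sigma)$. The result is a Laplacian flow starting at $\ep^{-3}\varphi_\ep$, so by uniqueness it equals $\ep^{-3}\varphi_\ep(\ep^2s)$. Proposition \ref{prop-app} and Lemma \ref{lem-en} give \eqref{main-est}. This proves (a).

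In case (b), $\hat\varphi+\sigma$ converges exponentially to the torsion-free structure $\bar\varphi$. The field $\hat Y+W(\sigma)$ decays exponentially in $C^\infty$, so its flow converges to a diffeomorphism. This proves (b).

For (c), there are a root $\delta$ and a point $X$ such that the projection $\delta^+$ of $\delta$ to the tangent plane at $(X,t)$ tends to zero as $t\nearrow t_*$. For $t<t_*$, take the complex structure on the fibre whose K\"ahler class is $\sqrt V\,\delta^+/|\delta^+|$. Then $\delta$ has type $(1,1)$ and positive degree $2\sqrt V|\delta^+|$, so it is effective by Riemann--Roch. Since its square is negative, an effective representative contains a smooth rational curve.

This curve is a minimal sphere of area at most $2\sqrt V|\delta^+|$. By the Gauss equation and Gauss--Bonnet, the fibre has a sectional curvature of at least $2\pi/(\sqrt V|\delta^+|)$. By \eqref{C0}, this tends to infinity as $t\nearrow t_*$. Now apply \eqref{main-est}, with $j\leq2$, on intervals $[0,t_1]$ with $t_1\nearrow t_*$.
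\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ex}]
Suppose a solution meets no wall on $[0,\infty]$, and let $\Pi$ be its limit plane. Apply \eqref{C0} from a large time $t_0$. It shows that every solution which is close to the given one at time $t_0$ has all its later tangent planes close to $\Pi$, and so meets no wall afterwards. Continuous dependence on $[0,t_0]$ then gives openness.

If $h$ has planar image, then $u$ is constant in \eqref{graph}, and the tangent plane never changes.

Suppose the data depend only on $X^1$. Then so do $u$ and $w$ at all times. For a root $\delta$, put $\nu=\langle h,\delta\rangle$. Then $\pt_2\nu$ and $\pt_3\nu$ are constants. If either is non-zero, the wall of $\delta$ is never met. Otherwise $\pt_1\nu$ is initially nowhere zero, and it satisfies $\pt_t(\pt_1\nu)=\pt_1(g^{11}\pt_1(\pt_1\nu))$. By the maximum principle it stays in its initial range for all $t\in[0,\infty]$.
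\end{proof}

\begin{rem}\label{rem-wall}
Walls can be reached in finite time, because the heat equation can create critical points (compare Damon \cite{Damon}). Take $2\pi$-periodic coordinates and
\[
 f=X^1+4\sin X^1\,(1-\cos2X^2)+17\cos X^2 .
\]
Then $\pt_2f=\sin X^2\,(16\sin X^1\cos X^2-17)$, and $\pt_1f=1$ wherever this vanishes. So $df$ has no zeros. The same holds as we decrease first the coefficient $4$, and then the coefficient $17$, to zero.

Let $n_1,n_2,n_3$ be an orthonormal basis of a positive plane orthogonal to just one pair of roots $\pm\delta$. Put $h=\sum X^in_i+\varrho f\delta$ and $w=1$. For small $\varrho>0$, the map $(\pt_ih):B\to\mathcal M$ is null-homotopic, so it lifts to hyperk\"ahler triples on $B\times K$. These come from a closed form $\Omega$, by the construction of $\beta_0$ in \S\ref{sec-app}.

As $\varrho\to0$, the function $-\varrho^{-1}\langle h(t),\delta\rangle$ converges smoothly to the heat flow of $f$. At $t=\log2$ and $X^2=0$, that heat flow has $X^1$-derivative $1+\frac{15}8\cos X^1$, which changes sign. The other two derivatives of $\langle h(t),\delta\rangle$ vanish on $X^2=0$ by symmetry. So for small $\varrho$ we are in case (c), with $t_*\leq\log2$.
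\end{rem}

\begin{thebibliography}{99}

\bibitem{Bar} D. Baraglia, \emph{Moduli of coassociative submanifolds and semi-flat $\GG_2$-manifolds}, J. Geom. Phys. \textbf{60} (2010).

\bibitem{Besse} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{Bryant} R. L. Bryant, \emph{Some remarks on $\GG_2$-structures}, Proceedings of G\"okova Geometry-Topology Conference 2005, 75--109.

\bibitem{BX} R. L. Bryant and F. Xu, \emph{Laplacian flow for closed $\GG_2$-structures: short time behavior}, arXiv:1101.2004.

\bibitem{Caf} L. A. Caffarelli, \emph{Regularity theorems for weak solutions of some nonlinear systems}, Comm. Pure Appl. Math. \textbf{35} (1982).

\bibitem{Damon} J. Damon, \emph{Local Morse theory for solutions to the heat equation and Gaussian blurring}, J. Differential Equations \textbf{115} (1995).

\bibitem{dMS} P. de Mottoni and M. Schatzman, \emph{Geometrical evolution of developed interfaces}, Trans. Amer. Math. Soc. \textbf{347} (1995).

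\bibitem{Don1} S. K. Donaldson, \emph{Adiabatic limits of co-associative Kovalev--Lefschetz fibrations}, in Algebra, geometry, and physics in the 21st century, Progr. Math. \textbf{324}, Birkh\"auser, 2017.

\bibitem{Don2} S. K. Donaldson, \emph{Some recent developments in K\"ahler geometry and exceptional holonomy}, arXiv:1808.03995.

\bibitem{Ecker} K. Ecker, \emph{Interior estimates and longtime solutions for mean curvature flow of noncompact spacelike hypersurfaces in Minkowski space}, J. Differential Geom. \textbf{46} (1997).

\bibitem{FHY} J. Fine, W. He and C. Yao, \emph{Convergence of the hypersymplectic flow on $T^4$ with $T^3$-symmetry}, arXiv:2404.15016.

\bibitem{HWY} H. Huang, Y. Wang and C. Yao, \emph{Cohomogeneity-one $\GG_2$-Laplacian flow on the $7$-torus}, J. Lond. Math. Soc. \textbf{98} (2018).

\bibitem{Huy} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

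\bibitem{Joyce} D. D. Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem{LaL} B. Lambert and J. D. Lotay, \emph{Spacelike mean curvature flow}, J. Geom. Anal. \textbf{31} (2021).

\bibitem{LL} C. Li and Y. Li, \emph{$C^0$ stability of torsion-free $\GG_2$ structures along the Laplacian flow}, arXiv:2611.26144.

\bibitem{LS} G. Li and I. M. C. Salavessa, \emph{Mean curvature flow of spacelike graphs}, Math. Z. \textbf{269} (2011).

\bibitem{Lieb} G. M. Lieberman, \emph{Second order parabolic differential equations}, World Scientific, 1996.

\bibitem{LW1} J. D. Lotay and Y. Wei, \emph{Laplacian flow for closed $\GG_2$ structures: Shi-type estimates, uniqueness and compactness}, Geom. Funct. Anal. \textbf{27} (2017).

\bibitem{LW2} J. D. Lotay and Y. Wei, \emph{Stability of torsion-free $\GG_2$ structures along the Laplacian flow}, J. Differential Geom. \textbf{111} (2019).

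\bibitem{LW3} J. D. Lotay and Y. Wei, \emph{Laplacian flow for closed $\GG_2$ structures: real analyticity}, Comm. Anal. Geom. \textbf{27} (2019).

\bibitem{PS} S. Picard and C. Suan, \emph{Flows of $\GG_2$-structures associated to Calabi--Yau manifolds}, Math. Res. Lett. \textbf{31} (2024).

\end{thebibliography}

\end{document}
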